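# Smooth density of states and Anderson–Bernoulli localization on the Bethe lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Anderson model on the Bethe lattice has a $C^\infty$ density of states at all energies, for every non-constant single-site law with finite moments. Bernoulli laws of any strength are included. We deduce dynamical localization for singular laws, at large disorder and near the spectral edge, under explicit conditions. We also show that the conductance of a Galton–Watson tree is absolutely continuous.

## 1. Results

Let $K\ge2$ and let $A$ be the adjacency operator of the $(K+1)$-regular tree. Let $H=A+V$, where the $V(x)$ are i.i.d. with law $\rho$. **Throughout, $\rho$ is not a point mass and has finite moments of all orders.** The density of states measure is $N(B)=\mathbb E\langle\delta_o,1_B(H)\delta_o\rangle$.

**Theorem 1.** $N$ is absolutely continuous, and its density belongs to $C^\infty(\mathbb R)$.

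This fails for constant $V$, where the density has square-root edges. It also fails for $K=1$, where Bernoulli disorder can produce a singular component [CKM].

Say that $H$ is *localized in $I$* if there are $C<\infty$ and $\theta<1/K$ such that
$$\mathbb E\sup_{|\varphi|\le1}|\langle\delta_x,\varphi(H)1_I(H)\delta_y\rangle|\le C\theta^{d(x,y)}\quad\text{for all }x,y.$$
Summed over spheres, this bound still decays exponentially. It therefore gives strong dynamical localization, and pure point spectrum in $I$ with exponentially decaying eigenfunctions [AW2, Ch. 7].

**Theorem 2.**

(a) If $\sup_a\rho([a,a+2])<1/(4K^2)$, then $H$ is localized in every bounded interval.

(b) If $\min\operatorname{supp}\rho=0$ and $\mathbb E\,(V+\sqrt K)^{-1}<1/K$, then $H$ is localized in a neighbourhood of the spectral edge $-2\sqrt K$.

Part (a) applies at large disorder whenever all atoms have mass below $1/(4K^2)$. Part (b) applies to $V\in\{0,\lambda\}$ when $\mathbb P(V=0)<K^{-1/2}$ and $\lambda$ is large. For the fair Bernoulli law on the 3-regular tree, it applies for every $\lambda>2$.

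**Theorem 3.** Consider a Galton–Watson tree whose offspring law has mean in $(1,\infty)$ and is not a point mass. Conditioned on survival, its effective conductance has an absolutely continuous law.

### Previous results

For general $\rho$, Hislop and Marx [HM] recorded even the continuity of the integrated density of states on the Bethe lattice as open. The best general bound I know is Bordenave's logarithmic modulus of continuity, proved for compactly supported laws on a class of Cayley graphs [B].

Stronger conclusions have needed regular laws or a perturbative regime:

- Absolute continuity holds if $\rho$ has a bounded density [W], and inside the free band at weak disorder [Kl].
- Analyticity holds for laws close to a Cauchy law [AK].
- Smoothness or local analyticity holds at high disorder for correspondingly regular densities [DK, Ka].

To my knowledge, Theorem 1 is new even for uniform and Gaussian disorder. In particular, it shows that the density of states is smooth across every mobility edge.

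The known localization theorems on the Bethe lattice assume at least Hölder regularity of $\rho$; see [AM, AW1, AW2, AL]. On $\mathbb Z^d$, Bernoulli localization near the edge is now known in all dimensions [CKM, DS, LZ, LLZ], and Imbrie [I] treated many-valued discrete laws at large disorder. I know of no such result for i.i.d. potentials on a regular tree.

Theorem 3 answers a question of Lyons, Pemantle and Peres [LPP].

### Method

Arcozzi [Ar] studies the branched continued fraction for tree capacities by freezing one subtree, which turns it into an iterated system of Möbius maps. Each map fixes a boundary point and need not contract. His transition lemma obtains the gain from compositions instead.

We apply this to the Green function. Freezing all subtrees but one gives a random translation followed by an inversion. Translations fix $\infty$ and give no gain there, but translation–inversion–translation does (inequality (6) and Lemma 10). The frozen subtrees have the same law as the unknown, so they supply the regularity that $\rho$ lacks.

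## 2. The random Möbius system

Fix $E_*>0$ and let $\mathcal D=\{z=E+i\eta:|E|<E_*,\ 0<\eta<1\}$. All constants are uniform in $z\in\mathcal D$, and we often omit $z$ from the notation.

The Green function $\Gamma\in\mathbb C_+$ at the root of the $K$-ary tree satisfies
$$\Gamma=-1/S,\qquad S=z-V+\Gamma_1+\dots+\Gamma_K, \tag{1}$$
where $V,\Gamma_1,\dots,\Gamma_K$ are independent and $\Gamma_i\overset d=\Gamma$. Put $J(w)=-1/w$ and $g_t(w)=-1/(t+w)$. Then $\Gamma=g_t(\Gamma_1)$, where $t=S-\Gamma_1$ is independent of $\Gamma_1$. Also
$$\operatorname{Im}\Gamma=|\Gamma|^2\Big(\eta+\sum_i\operatorname{Im}\Gamma_i\Big). \tag{2}$$
Since $|\Gamma_i|\le1/\eta$, the variable $1/\operatorname{Im}\Gamma\le|S|^2/\eta$ has all moments. Taking logarithms in (2) and using the AM–GM inequality gives the standard bound $\mathbb E\log|S|\ge\frac12\log K$.

We also need a real form of (1). Let $P_w$ be the Cauchy law with centre $\operatorname{Re}w$ and scale $\operatorname{Im}w$. Then $P_w*P_{w'}=P_{w+w'}$ and $J_*P_w=P_{Jw}$. Hence $\nu=\nu_z=\mathbb EP_\Gamma$ is the law of a real variable $X$ satisfying
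$$X\overset d=-1/Y,\qquad Y=W+X_1+\dots+X_K,\qquad W=E-V+\eta\,\mathcal C. \tag{3}$$
Here $\mathcal C$ is standard Cauchy, $X_i\sim\nu$, and $V,\mathcal C,X_1,\dots,X_K$ are independent.

Let $m=\mathbb EP_S$ be the law of $Y$, and let $\sigma$ be the law of $\tau_i=Y-X_i$. Write $\tau=\tau_1$. Then
$$\nu=\mathbb E(g_\tau)_*\nu,\qquad \mathbb E\log|Y|=\mathbb E\log|S|\ge\tfrac12\log K. \tag{4}$$

The next lemma is Furstenberg's maximal-atom argument.

**Lemma 4.** Let $t$ be a non-constant complex random variable. A probability measure $\mu=\mathbb E(g_t)_*\mu$ on the Riemann sphere has no atoms.

*Proof.* Otherwise the finite set of atoms of maximal mass is invariant under almost every $g_t$. It is then invariant under a nontrivial translation $g_t^{-1}g_{t'}$, so it equals $\{\infty\}$. But $g_t(\infty)=0$. ∎

## 3. No atoms in the limit

**Proposition 5.** Every weak limit on $\hat{\mathbb R}=\mathbb R\cup\{\infty\}$ of laws $\nu_{z_n}$, $z_n\in\mathcal D$, is non-atomic. Consequently $\sup_z\sup_{|I|\le\delta}\nu_z(I)\to0$ as $\delta\to0$, where $I$ ranges over intervals.

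*Proof.* Pass to a subsequence along which $z_n$ converges and $W$, the $X_i$ and all partial sums $W+\sum_{i\in I}X_i$ converge jointly in law on $\hat{\mathbb R}$. Keep the same notation for the limits.

Independence, exchangeability and $X\overset d=JY$ persist. Each additive relation persists unless both summands are infinite. The variable $W$ is finite and non-constant.

Let $p=\nu\{\infty\}$. If $p=0$, Lemma 4 finishes the proof. Suppose $p>0$.

*Step 1: counting.* Let $\mathcal A$ be the set of atoms of $\nu$. Put
$$a=\nu(\mathcal A),\qquad q=\nu\{0\}=\mathbb P(Y=\infty),\qquad n_\infty=\#\{i:X_i=\infty\}.$$
If $Y=\infty$, then $n_\infty\ge1$. Before the limit, the $X_i$ are all large and of the same sign with probability at least $(p/2)^K-o(1)$. So $\mathbb P(Y=\infty,n_\infty=K)>0$, and
$$\mathbb E[n_\infty;Y=\infty]>q>0.$$

Let $\mathcal B$ be the event that $Y$ is a finite atom of its law. Then $\mathbb P(\mathcal B)=a-q$ and $\mathbb E[n_\infty;\mathcal B]<Kp-q$. Since $a\ge p+q$,
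$$K\,\mathbb P(\mathcal B,X_1\ne\infty)>K(a-q)-Kp+q\ge a-p.$$

When two independent variables are finite and their sum lies in a given countable set, each is almost surely an atom of its own law. Thus $\mathbb P(\mathcal B,X_1\ne\infty)\le(a-p)s$, where $s$ is the total mass of the finite atoms of $\sigma$. We conclude that $Ks>1$.

By the same observation, $X_2,\dots,X_K\in\mathcal A$ almost surely when $\tau$ is a finite atom. So for all sufficiently large finite sets $T$ of finite atoms of $\sigma$ and $F_0\subset\mathcal A$,
$$\kappa:=K\,\mathbb P(\tau\in T;\ X_2,\dots,X_K\in F_0)>1.$$

*Step 2: a Markov chain.* Let $\bar\tau$ have the law of $\tau$ conditioned on this event. Let $P$ be the Markov kernel $x\mapsto g_{\bar\tau}(x)$, which preserves $\mathcal A$. Put $F=\bigcup_{t\in T}g_t(F_0)\subset\mathcal A$.

If $B\cap F=\emptyset$, the $K$ events
$$\{\tau_i\in T,\ X_j\in F_0\text{ for }j\ne i,\ g_{\tau_i}(X_i)\in B\}$$
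are disjoint, because the $i$th forces $X_i\notin F_0$. Therefore
$$\nu(B)\ge\kappa\,(\nu P)(B)\qquad\text{whenever }B\cap F=\emptyset. \tag{5}$$

Taking $B=\mathcal A^c$ gives $\nu(\mathcal A^c)\ge\kappa\nu(\mathcal A^c)$. So $X$ and $Y$ are purely atomic. Since $Y=W$ when all the $X_i$ vanish, $W$ is purely atomic too, and it has at least two atoms. Enlarge $T$ to contain two of them and $F_0$ to contain $0$. Then $\bar\tau$ is non-constant.

Iterating (5) shows that the chain started at $x\in\mathcal A$ avoids $F$ at times $1,\dots,n$ with probability at most $\kappa^{-n}/\nu\{x\}$. Return times to the finite set $F$ thus have finite means. So the chain has a stationary probability measure on the countable set $\mathcal A$, contradicting Lemma 4. ∎

## 4. A uniform Hölder bound

We use energies of small exponent, an idea taken from [GKM].

**Proposition 6.** There is $\beta\in(0,1)$ such that, for all real $c,d$ with $c^2+d^2=1$ and all $L\ge1$,
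$$\mathbb P\big(|cX+d|\notin[1/L,L]\big)\le CL^{-\beta}.$$

*Proof.* For $0<\alpha\le\frac12$, put $\|\mu\|^2=\iint|x-y|^{-\alpha}\,d\mu\,d\mu$. This is a translation-invariant Hilbert norm, monotone on positive measures. It is finite for $\nu_z$, which has a bounded density. Since $|Jx-Jy|=|x-y|/|xy|$,
$$\|J_*\mu\|=\||x|^\alpha\mu\|.$$
The constants below do not depend on $\alpha$ until we fix it.

For $U\ge1$, Jensen's inequality applied to $m=\sigma*\nu$ gives
$$\||x|^\alpha1_{|x|>U}\nu\|=\|1_{|x|<1/U}m\|\le\varepsilon(U)\|\nu\|, \tag{6}$$
where $\varepsilon(U)^2=\sup_{z,x}\mathbb P(|x+\tau|<1/U)$. Since $\tau$ contains the independent summand $X_2$, Proposition 5 gives $\varepsilon(U)\to0$ as $U\to\infty$.

*Convolution contracts.* Let $\nu^h$ denote the translate of $\nu$ by $h$. Choose:

- $h_0>0$ with $\mathbb P(|V-V'|\ge h_0)>0$, where $V'$ is an independent copy of $V$;
- $U_0$ with $\varepsilon(U_0)\le\frac18$;
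- an integer $k\ge(2U_0+1)/h_0$.

For $|h|\ge h_0$, splitting $\nu$ at $|x|=U_0$ gives $\langle\nu,\nu^{kh}\rangle\le1+\frac14\|\nu\|^2$. Hence
$$k^2\|\nu-\nu^h\|^2\ge\|\nu-\nu^{kh}\|^2\ge\tfrac32\|\nu\|^2-2.$$
Moreover $\|m\|^2\le\|\mathbb E\nu^{-V}\|^2=\|\nu\|^2-\frac12\mathbb E\|\nu-\nu^{V-V'}\|^2$. So for some $c_0>0$,
$$\|m\|\le(1-c_0)\|\nu\|+C.$$

*Inversion costs little.* Write $Y$ as the sum of the $K+2$ terms $E-V,\eta\mathcal C,X_1,\dots,X_K$. If $|Y|>(K+2)U$, the largest term $Z$ satisfies $|Z|>U$ and $|Y|^\alpha\le(K+2)|Z|^\alpha$. Therefore
$$\|\nu\|=\||x|^\alpha m\|\le((K+2)U)^\alpha\|m\|+\varepsilon'(U)\|\nu\|+C,$$
where
$$\varepsilon'(U)=(K+2)\Big(K\varepsilon(U)+\sup_{|E|\le E_*}\mathbb E\big[|E-V|;|E-V|>U\big]\Big)\to0.$$
The constant $C$ accounts for the Cauchy term: after inversion, it has density at most $1$ on $[-1,1]$.

Choose $U$ with $\varepsilon'(U)\le c_0/4$, and then $\alpha$ with $((K+2)U)^\alpha(1-c_0)\le1-c_0/2$. We obtain $\|\nu\|+\|m\|\le C$.

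Thus $\nu(I)+m(I)\le C|I|^{\alpha/2}$ for all intervals $I$. The charts $x$ and $Jx$ cover $\hat{\mathbb R}$, so the angle $\vartheta$ of the vector $(X,1)$ has a uniformly Hölder law. The claim follows from $|cX+d|=|\cos(\vartheta-\vartheta_0)/\sin\vartheta|$, where $\vartheta_0$ is the angle of $(c,d)$. ∎

## 5. Uniform Fourier decay

Matrices act by Möbius maps, with $g_t=\begin{pmatrix}0&-1\\1&t\end{pmatrix}$. Renewal decompositions like the next one are used in Li's work on stationary measures; see [Li].

**Lemma 7.** For each $\epsilon>0$ there is $B$ with the following property. For all $R\in SO(2)$ and $r\in(0,1)$,
$$R(X)\overset d=y+\kappa R'(X'),$$
where $X'\sim\nu$ is independent of the random triple $(y,\kappa,R')\in\mathbb R\times(0,r]\times SO(2)$, and $\mathbb P(\kappa<r/B)\le\epsilon$.

*Proof.* For a row vector $v=(c,d)$, put $\Psi(v)=\mathbb E\log|cX+d|$. Proposition 6 gives $|\Psi(v)-\log|v||\le C$. By (3),
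$$\mathbb E\Psi(vg_\tau)=\mathbb E\log|dY-c|=\Psi(v)+\mathbb E\log|Y|.$$

Let $M_k$ be $R$ multiplied on the right by $kn_0$ independent copies of $g_\tau$. Let $Z_k$ be the logarithm of the length of its bottom row. By (4), we can fix $n_0$ so that the increments of $Z_k$ have conditional mean at least $1$.

Since $\|g_\tau^{\pm1}\|\le1+|\tau|$, the absolute increments are dominated by i.i.d. variables $D_k$, each independent of the past, with $\mathbb Ee^{\beta D_k/2}\le C$. So for a small fixed $\gamma>0$,
$$\mathbb E[e^{-\gamma(Z_{k+1}-Z_k)}\mid\text{past}]\le1-\gamma/2.$$
Hence $Z_k\to\infty$, and the expected number of visits to any unit interval is at most $2e^\gamma/\gamma$.

Let $k_*$ be the first time that $Z_k\ge b:=\frac12\log(1/r)$. Summing over the position before the last jump gives
$$\mathbb P(Z_{k_*}>b+s)\le C\sum_{j\ge0}\mathbb P(D_1>s+j)\le Ce^{-\beta s/2}.$$
By (4), $(M_k)_*\nu$ is a bounded measure-valued martingale, so $R_*\nu=\mathbb E(M_{k_*})_*\nu$. Finally, the Iwasawa decomposition gives $M_{k_*}(x)=y+e^{-2Z_{k_*}}R'(x)$. ∎

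**Proposition 8.** $\sup_{z\in\mathcal D}|\mathbb Ee^{i\lambda X}|\to0$ as $\lambda\to\infty$.

*Proof.* Define
$$\omega(L)=\sup\{|\mathbb Ee^{i\lambda R(X)}|:z\in\mathcal D,\ R\in SO(2),\ \lambda\ge L\},\qquad \omega_\infty=\lim_{L\to\infty}\omega(L).$$
We show that $\omega_\infty<1$ and $\omega_\infty\le\omega_\infty^2$.

First apply Lemma 7 with $\epsilon=\frac12$ and $r=1/\lambda$. With probability at least $\frac12$, we have $\lambda\kappa\in[1/B,1]$. By Proposition 5, the laws of $R'(X)$ are tight on $\mathbb R$ and have only non-atomic limits. The moduli of their characteristic functions on $[1/B,1]$ are therefore uniformly bounded away from $1$. So $\omega_\infty<1$.

Next apply Lemma 7 independently to $X_1$ and $X_2$ in (3), with $r=\lambda^{-2/3}$. This gives
$$Y=Y_0+\delta,\qquad\delta=\kappa_1R_1(X_1')+\kappa_2R_2(X_2'),$$
where $X_1',X_2'$ are independent of each other and of $(Y_0,\kappa_1,\kappa_2,R_1,R_2)$. Let $(c,d)$ be the bottom row of the rotation $F=RJ$. Then $R(X)\overset d=F(Y)$, and
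$$F(Y)=F(Y_0)+\frac{\delta}{(cY_0+d)^2}-\frac{c\,\delta^2}{(cY+d)(cY_0+d)^2}.$$

By Proposition 6, the variables $\delta/r$ and $|cY+d|^{\pm1}$ are tight, uniformly in all parameters. Since $\lambda r^2\to0$, the last term multiplied by $\lambda$ tends to $0$ in probability. Since $\lambda r\to\infty$, the frequencies $\lambda_j=\lambda\kappa_j/(cY_0+d)^2$ tend to $\infty$ in probability. Both limits are uniform in $z$ and $R$.

Integrating first over $X_1',X_2'$ gives
$$|\mathbb Ee^{i\lambda R(X)}|\le\mathbb E[\omega(\lambda_1)\omega(\lambda_2)]+o(1)=\omega_\infty^2+o(1).$$
Thus $\omega_\infty=0$. ∎

## 6. Smoothing

We use the Fourier form of (1), as in [AK, Kl]. Identify a function $f(\xi)$ on $[0,\infty)$ with the radial function $f(|x|^2)$ on $\mathbb R^2$. Write $\dot f=df/d\xi$ and $e_s(\xi)=e^{i\xi s}$. Let $\mathcal H=W^{1,2}(0,\infty)$.

The unitary Fourier transform $\mathcal Ff(x)=\pi^{-1}\int e^{-2ix\cdot y}f(y)\,dy$ satisfies $\mathcal Fe_s=(i/s)e_{-1/s}$ for $s\in\mathbb C_+$. The $e_s$ span a dense subspace of $\mathcal H$. So $e_s\mapsto e_{-1/s}$ extends to a unitary operator $\mathcal J$ on $\mathcal H$, with
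$$\mathcal Jf=-\mathcal F\dot f,\qquad(\mathcal Jf)^{\displaystyle\cdot}=-\mathcal Ff,\qquad(\mathcal Jf)(0)=f(0). \tag{7}$$

Let $\mathcal X$ be the Fréchet algebra of those $f\in\mathcal H$ for which $f$ and $\dot f$ are Schwartz functions on $\mathbb R^2$. Bounded subsets of $\mathcal X$ are relatively compact, and $\mathcal J$ is continuous on $\mathcal X$.

Put $u=u_z=\mathbb Ee_\Gamma$ and $k=k_z=\mathbb Ee_{z-V}$. Then $u(\xi)=\mathbb Ee^{i\xi X}$, and (1) becomes
$$u=\mathcal Jv,\qquad v=ku^K. \tag{8}$$
Because $V$ has all moments, the $x$-derivatives of order $j$ of $k$ and $\dot k$ are uniformly $O(\langle x\rangle^j)$. Here $\langle x\rangle=(1+|x|^2)^{1/2}$.

**Proposition 9.** The family $\{u_z:z\in\mathcal D\}$ is bounded in $\mathcal X$.

*Proof.* For fixed $z$, both $u$ and $\dot u$ decay faster than any power, since $1/\operatorname{Im}\Gamma$ has all moments. This justifies the absorptions below.

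By (7), $\|\dot u\|_2=\|v\|_2\le\|u^K\|_2$. Since $|u|\le1$,
$$\|u\|_2=\|\dot v\|_2\le C\|u^K\|_2+K\|\dot u\|_2\le C\|u^K\|_2.$$
Proposition 8 gives $\|u^K\|_2\le\epsilon\|u\|_2+C_\epsilon$ for every $\epsilon>0$. Hence $\|u\|_2\le C$, and
$$\|\dot u\|_\infty\le C\|v\|_1\le C\|u\|_2^2\le C.$$

For an integer $r\ge1$, let $|f|_r=\|\langle x\rangle^rf\|_2$, and let $\|f\|_{(r)}$ be the Sobolev norm of order $r$ on $\mathbb R^2$. We use the standard interpolation and product inequalities
$$\|\langle x\rangle^j\nabla^{r-j}f\|_2\le C(|f|_r+\|f\|_{(r)}),\qquad \|fg\|_{(r)}\le C(\|f\|_\infty\|g\|_{(r)}+\|g\|_\infty\|f\|_{(r)}).$$

Put $Q=|u|_r+|\dot u|_r$ and $Q'=|u^K|_r+|u^{K-1}\dot u|_r$. The Fourier transform exchanges the two kinds of norm, so
$$\|u\|_{(r)}+\|\dot u\|_{(r)}\le C(|v|_r+|\dot v|_r)\le CQ'.$$
Using this, Leibniz's rule and the two inequalities above,
$$Q\le C(\|v\|_{(r)}+\|\dot v\|_{(r)})\le C\big(Q'+\|u^K\|_{(r)}+\|u^{K-1}\dot u\|_{(r)}\big)\le CQ'.$$
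Proposition 8 gives $Q'\le\epsilon Q+C_\epsilon$. So all these norms are uniformly bounded, for every $r$. ∎

The linearization of (8) is
$$\Lambda_zf=\mathcal J(b_zf),\qquad b_z=Kk_zu_z^{K-1}=K\,\mathbb Ee_t .$$
The $b_z$ are bounded in $\mathcal X$, so the $\Lambda_z$ are uniformly bounded on $\mathcal H$ and equicontinuous on $\mathcal X$.

**Lemma 10 (transition lemma).** The set $\{\Lambda_z^2f:z\in\mathcal D,\ \|f\|_{\mathcal H}\le1\}$ is bounded in $\mathcal X$.

*Proof.* Follow the pair $(f,\dot f)$. After multiplication by $b_z$, all the norms $|\cdot|_r$ of the pair are bounded. After applying $\mathcal J$, all the norms $\|\cdot\|_{(r)}$ are bounded. A second multiplication by $b_z$ gives a bounded set in $\mathcal X$, and $\mathcal J$ is continuous there. ∎

## 7. Proof of Theorem 1

**Proposition 11.** $\|f\|_{\mathcal H}\le C\|(1-\Lambda_z)f\|_{\mathcal H}$ for all $f\in\mathcal H$ and $z\in\mathcal D$.

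*Proof.* Suppose $\|f_n\|_{\mathcal H}=1$ and $(1-\Lambda_{z_n})f_n\to0$. Then $f_n-\Lambda_{z_n}^2f_n\to0$. By Lemma 10, we may assume that $z_n\to z$, that $b_{z_n}\to b$ in $\mathcal X$, and that $f_n\to f$ in $\mathcal H$, where
$$0\ne f\in\mathcal X,\qquad f=\mathcal J(bf).$$
Since $f(0)=Kf(0)$, we have $f(0)=0$.

The identity $P_w(|x|\ge|w|)=\frac12$ and Proposition 6 show that $\Gamma(z_n)$ and $S(z_n)$ are tight. We may assume they converge in law. The limits, denoted $\Gamma$ and $S$, lie in $\overline{\mathbb C_+}\setminus\{0\}$ and satisfy (1) and (2). Also $b=K\mathbb Ee_t$.

Let $\mathcal Lf(w)=\int_0^\infty e^{i\xi w}f(\xi)\,d\xi$. If $\gamma\in\mathcal X$ and $\gamma(0)=0$, then (7) and an integration by parts give
$$\mathcal L\mathcal J\gamma(w)=w^{-2}\mathcal L\gamma(-1/w),\qquad(1+|w|^2)|\mathcal L\gamma(w)|\le\|\gamma\|_1+\|\mathcal J\gamma\|_1. \tag{9}$$

Put $\chi=\mathcal Lf$ and $\psi=\mathcal L(bf)$. These functions are holomorphic in $\mathbb C_+$, continuous on its closure, and $O((1+|w|^2)^{-1})$. Moreover $\chi\not\equiv0$, and
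$$\psi(w)=K\,\mathbb E\chi(w+t),\qquad\chi(s)=s^{-2}\psi(-1/s).$$
In particular,
$$\Delta(w):=K\,\mathbb E|\chi(w+t)|-|\psi(w)|\ge0.$$

By (2), the probability that $\Gamma$ is real vanishes if $\operatorname{Im}z>0$, and equals its own $K$th power otherwise. So it is $0$ or $1$. There are three cases.

**Case 1: $\operatorname{Im}\Gamma>0$ almost surely.** By (2),
$$\mathbb E[\operatorname{Im}\Gamma\,|\psi(\Gamma)|]\ge K\,\mathbb E[\operatorname{Im}\Gamma_1\,|\chi(S)|]=\mathbb E[\operatorname{Im}\Gamma\,(|\psi|+\Delta)(\Gamma)].$$
Hence $\Delta(\Gamma)=0$ almost surely. By Lemma 4, $S$ has no atoms, so $\chi(S)\ne0$ almost surely.

Equality in the triangle inequality now gives $\arg\chi(S)=\arg\psi(\Gamma_i)$ for each $i$. Since $\Gamma_1$ and $\Gamma_2$ are independent, this argument is almost surely constant. Then $\chi(S)=\Gamma^2\psi(\Gamma)$ forces $\Gamma^2>0$, which is impossible in $\mathbb C_+$.

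**Case 2: $\Gamma$ is real, with full support.** We return to the approximating sequence, writing $t_n$ for $t$ at $z_n$. Let $\pi_n(dw)$ be proportional to $\operatorname{Im}w\,\mathbb P(\Gamma(z_n)\in dw)$, normalized by $\int(1+|w|^2)^{-1}d\pi_n=1$. For Borel $F\ge0$, (2) gives
$$K\int\mathbb E\big[|w+t_n|^{-2}F(g_{t_n}w)\big]\,d\pi_n(w)\le\int F\,d\pi_n. \tag{10}$$

Choose $L\ge2$ with $\mathbb P(|t_n|\le L/2)\ge\frac12$ for all $n$. Taking $F=1_{|w|\le1}$ in (10) gives
$$\int_{|w|>L}(1+|w|^2)^{-1}d\pi_n\le4\pi_n(|w|\le1).$$
Hence $\pi_n(|w|\le L)\ge\frac15$.

Put $\psi_n=\mathcal L(b_{z_n}f)$ and $\Delta_n(w)=K\mathbb E|\chi(w+t_n)|-|\psi_n(w)|\ge0$. Taking $F=|\psi|$ in (10) and using (9),
$$\int\Delta_n\,d\pi_n\le\sup_w\,(1+|w|^2)|\psi(w)-\psi_n(w)|\to0.$$
So there are points $|w_n|\le L$ with $\Delta_n(w_n)\to0$. A limit point $w\in\overline{\mathbb C_+}$ satisfies $\Delta(w)=0$.

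Since $t$ has support $\mathbb R$, some unimodular multiple of $\chi$ is real on the line $w+\mathbb R$. It is bounded and holomorphic above that line, so it is constant by reflection. It decays at infinity, so $\chi\equiv0$, a contradiction.

**Case 3: $\Gamma$ is real, and its support omits an arc of $\hat{\mathbb R}$.** By Proposition 9, $\Gamma$ and $S$ have continuous densities. Let $\mathcal O$ be the interior in $\hat{\mathbb R}$ of the support of $\Gamma$. Then $\Gamma\in\mathcal O$ almost surely, and $J\mathcal O$ is the interior of the support of $S$.

We have $\infty\notin\mathcal O$, since otherwise $\Gamma_1+\Gamma_2$, and hence $\Gamma$, would have full support. So the components of $\mathcal O$ are bounded intervals or half-lines.

For a real point $x$ of an arc $I$ with distinct endpoints $c,d$, put
$$\ell_I(x)=\frac{|x-c||x-d|}{|c-d|},$$
taking the limit if an endpoint is infinite. This reciprocal hyperbolic density is strictly increasing in $I$, and $\ell_{JI}(Jx)=x^{-2}\ell_I(x)$. Let $\ell(x)=\ell_I(x)$, where $I$ is the component of $\mathcal O$ containing $x$. Then $\ell(x)\le C(1+x^2)$.

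Let $I_i$ be the component containing $\Gamma_i$. The interval $I=z-V+I_1+\dots+I_K$ lies in $J\mathcal O$. Therefore
$$\Gamma^{-2}\ell(\Gamma)\ge\ell_I(S)\ge\sum_i\ell(\Gamma_i). \tag{11}$$
The second inequality is the superadditivity of $(1/r+1/r')^{-1}$ in the distances $r,r'$ to the two endpoints.

With positive probability, (11) is strict. Indeed, suppose all the $\Gamma_i$ lie in one component.

- If it is bounded, strict concavity of $\ell$ there makes the second inequality strict almost surely.
- If it is $(c,\infty)$, the first inequality is strict whenever $V<\sup\operatorname{supp}\rho$. The other half-line is symmetric.

By boundary uniqueness for bounded holomorphic functions, $\chi(S)\ne0$ almost surely. Multiplying (11) by $|\chi(S)|=\Gamma^2|\psi(\Gamma)|$ gives
$$\mathbb E[\ell(\Gamma)|\psi(\Gamma)|]>K\,\mathbb E[\ell(\Gamma_1)|\chi(S)|]\ge\mathbb E[\ell(\Gamma_1)|\psi(\Gamma_1)|].$$
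The two outer terms are finite and equal, a contradiction. ∎

*Proof of Theorem 1.* The map $z\mapsto u_z$ is pointwise holomorphic and bounded in $\mathcal X$, so it is holomorphic into $\mathcal X$. Differentiating (8) $j\ge1$ times gives
$$(1-\Lambda_z)\partial_z^ju=F_j.$$
Here $F_j$ is $\mathcal J$ applied to a linear combination of products of one factor $\xi^lk_z$ and $K$ factors $\partial_z^iu$ with $i<j$.

By induction, $F_j$ is bounded in $\mathcal X$. Proposition 11 then bounds $\partial_z^ju$ in $\mathcal H$. The identity
$$\partial_z^ju=\Lambda_z^2\partial_z^ju+(1+\Lambda_z)F_j$$
and Lemma 10 bound it in $\mathcal X$. So $u_z$ extends smoothly to $\overline{\mathcal D}$, with values in $\mathcal X$.

On the full tree the root has $K+1$ neighbours, and $-1/s=i\int_0^\infty e^{i\xi s}d\xi$. Hence
$$\int\frac{N(dx)}{x-z}=i\int_0^\infty k_z\,u_z^{K+1}\,d\xi.$$
The right side is smooth on $\overline{\mathcal D}$. Since $E_*$ is arbitrary, Stieltjes inversion proves the theorem. ∎

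## 8. Proof of Theorem 2

Let $h_z$ and $\sigma_z$ denote the densities of $Y$ and $\tau$. Their Fourier transforms on $\xi\ge0$ are $v_z$ and $b_z/K$, so they extend continuously to real $z$. On $L^2(\mathbb R)$, define
$$Uf(x)=|x|^{-1}f(-1/x),\qquad M_zf=\sigma_z*f,\qquad T_z=UM_z.$$
The operator $U$ is unitary, and $T_z$ is norm continuous on $\overline{\mathcal D}$.

This is the operator of Kunz and Souillard [KS], with $\sigma_z$ in place of the single-site density. The next criterion is a version for arbitrary laws of the one in [AAT, AW1].

**Proposition 12.** If $T_E$ has spectral radius less than $1/K$, then $H$ is localized in a neighbourhood of $E$.

*Proof.* Let $d(x,y)=n\ge1$. By the Schur complement formula,
$$G(x,y;z):=\langle\delta_x,(H-z)^{-1}\delta_y\rangle=\pm1/\det\big(A_{\rm path}-\operatorname{diag}(s_0,\dots,s_n)\big),$$
where $A_{\rm path}$ is the adjacency matrix of the path from $x$ to $y$. The $s_j$ are independent. The end terms $s_0,s_n$ have the law of $S$, and the others have the law of $t$.

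The determinant is affine in each variable. It does not vanish when $s_n\in\mathbb C_+$ and the other $s_j$ lie in $\overline{\mathbb C_+}$: a null vector would vanish at the last site, and hence everywhere.

Apply the Poisson formula successively in $s_0,\dots,s_{n-1}$. It shows that $\mathbb E|\operatorname{Im}G|$ can only increase when these variables are replaced by independent real variables with densities $h_z,\sigma_z,\dots,\sigma_z$.

After this replacement, $G=\pm y_0\cdots y_n$, where $y_0=-1/s_0$ and $y_j=g_{s_j}(y_{j-1})$. By induction, for $j<n$ the measure $\mathbb E[|y_0\cdots y_j|;\,y_j\in dy]$ has density $T_z^jUh_z$. Averaging over $s_n$ turns $\operatorname{Im}y_n$ into $\pi h_z(-y_{n-1})$. Thus
$$\mathbb E|\operatorname{Im}G(x,y;z)|\le\pi\|h_z\|_2^2\,\|T_z^{n-1}\|.$$
By norm continuity, the right side is at most $C\theta^n$, with $\theta<1/K$, for all $z$ near $E$.

The spectral measure $\mu_{xy}$ of $H$ between $\delta_x$ and $\delta_y$ is real. So for open $I$,
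$$|\mu_{xy}|(I)\le\liminf_{\eta\downarrow0}\frac1\pi\int_I|\operatorname{Im}G(x,y;E'+i\eta)|\,dE'.$$
Fatou's lemma completes the proof. ∎

*Proof of (a).* Let $Q=\sup_a\rho([a,a+2])$, and let $P$ be multiplication by $1_{[-1,1]}$. The law $\sigma$ gives mass at most $Q$ to any interval of length $2$. Schur's test therefore gives
$$\|PM\|,\ \|MP\|\le Q^{1/2},\qquad\|PMP\|\le Q.$$

Since $J$ exchanges $[-1,1]$ with its complement, $U=PU+UP$. Expanding $T^n$ gives $2^n$ terms. Each contains $n$ factors $P$, of which at least $n-1$ are adjacent to an $M$. Hence $\|T^n\|\le2^nQ^{(n-1)/2}$.

The spectral radius is thus at most $2\sqrt Q<1/K$ at every energy. Apply Proposition 12 and compactness. ∎

*Proof of (b).* For $E<-2\sqrt K$, comparison with the free resolvent gives $0\le\Gamma(E)\le K^{-1/2}$. From now on let $E=-2\sqrt K$. By continuity, $\nu_E$ is supported in $[0,K^{-1/2}]$. Consequently
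$$\tau\le-(V+\sqrt K+K^{-1/2}).$$
So $g_\tau$ preserves $[0,K^{-1/2}]$, and there $g_\tau'=g_\tau^2\le(V+\sqrt K)^{-2}$. A product $g$ of $n$ independent copies of $g_\tau$ therefore satisfies
$$\|g\|\ge g'(0)^{-1/2}\ge\prod_{j=1}^n(V_j+\sqrt K).$$

Let $\mathbf e(x)=\langle x\rangle^{-1}$ and $v_\vartheta=(\cos\vartheta,\sin\vartheta)^T$. For some angle $\vartheta_g$,
$$|gv_\vartheta|\ge\max\big(\|g\||\cos(\vartheta-\vartheta_g)|,\ \|g\|^{-1}\big).$$
A change of variables then gives, for each $s\in(0,1)$,
$$\langle T^n\mathbf e,\mathbf e\rangle=\mathbb E\int_0^\pi\frac{d\vartheta}{|gv_\vartheta|}\le C_s\,\mathbb E\|g\|^{-s}\le C_s\big(\mathbb E(V+\sqrt K)^{-s}\big)^n.$$

It remains to bound the operator norm by this matrix element. The density $\sigma$ is bounded and has all moments, so $\langle x\rangle\sigma\in L^1\cap L^2$.

If $\|f\|_2\le1$, then $F=UMf$ satisfies $\|F\|_2\le1$ and $|F(x)|\le\|\sigma\|_2/|x|$. So $\langle x\rangle F$ is bounded in $L^2+L^\infty$, which gives $|MUMf|\le C\mathbf e$. The same holds with $M^*$ in place of $M$.

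All these operators preserve positivity, $U\mathbf e=\mathbf e$, and $T^{n+4}=U(MUM)T^nU(MUM)$. Hence
$$\|T^{n+4}\|\le C\langle T^n\mathbf e,\mathbf e\rangle.$$
Letting $s\uparrow1$ bounds the spectral radius by $\mathbb E(V+\sqrt K)^{-1}<1/K$. Apply Proposition 12. ∎

## 9. Proof of Theorem 3

We return to the capacity recursion used in [Ar]. No uniformity in a parameter is needed here, so we can quote the following case of a theorem of Li [Li].

> Suppose that a law on $SL_2(\mathbb R)$ satisfies $\mathbb E\|g\|^\delta<\infty$ for some $\delta>0$, and that its support generates a Zariski dense subgroup. If its stationary measure $\nu$ has compact support in $\mathbb R$, then $|\hat\nu(\xi)|=O(|\xi|^{-\epsilon})$ for some $\epsilon>0$.

Deleting the finite subtrees reduces us to an offspring variable $Z\ge1$. Its law $(p_k)$ still has finite mean and is not a point mass.

Attach a unit edge above the root. This replaces the conductance by its image under $\phi(x)=x/(1+x)$, which does not affect absolute continuity. The tree is almost surely transient, so the new conductance $C$ lies in $(0,1)$. It satisfies
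$$C\overset d=\phi(C_1+\dots+C_Z).$$

Freeze all subtrees but the first. The law $\nu$ of $C$ is then stationary for the maps $x\mapsto\phi(x+t)$, where $t=C_2+\dots+C_Z$ is non-constant and integrable. The group they generate contains a nontrivial translation and a map that moves $\infty$, so it is Zariski dense. Hence $|\hat\nu(\xi)|=O(|\xi|^{-\epsilon})$.

If $Z$ is unbounded, then $\nu^{*k}$ is absolutely continuous for some $k$ with $p_k>0$. So the singular mass $s$ of $\nu$ is less than $1$. The recursion gives $s\le\sum_kp_ks^k$, which forces $s=0$.

If $Z$ is bounded, iterate the recursion to obtain
$$\nu=\sum_{n\ge1}p_1^{n-1}(\phi^{\circ n})_*\sum_{k\ge2}p_k\nu^{*k},\qquad\phi^{\circ n}(x)=\frac{x}{1+nx}.$$
On each Sobolev space $W^{r,2}(\hat{\mathbb R})$, push-forward by $\phi^{\circ n}$ has norm at most polynomial in $n$. Convolution with $\nu$ gains $\epsilon$ derivatives, and $p_1<1$. So $\nu\in W^{r,2}$ implies $\nu\in W^{r+\epsilon,2}$. Starting from $r=-1$, we conclude that $\nu$ has a smooth density. ∎
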